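\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\setenumerate{label=(\alph*), font=\normalfont}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title[Exceptional collections of line bundles on toric threefolds]{Asymptotics of exceptional collections of line bundles on smooth toric threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth projective toric threefolds that have no full
exceptional collection of line bundles, and we determine how short the
longest collection can be. If the Grothendieck group has rank $n$, then
there is always an exceptional collection of line bundles whose length is at
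least a constant times $n^{\log_3 2}$, and this exponent is the best possible.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth proper toric variety over an algebraically closed field $k$.
As in \cite{ABKW}, we call a line bundle \emph{immaculate} if all of its
cohomology groups are zero. A sequence of line bundles
$\mathcal{L}_1,\ldots,\mathcal{L}_s$ is an \emph{exceptional collection} if
$\mathcal{L}_i\otimes\mathcal{L}_j^{-1}$ is immaculate whenever $i<j$, and it is
\emph{full} if it generates the derived category. We write $\ell(X)$ for the
largest length of an exceptional collection of line bundles on $X$.
Then $\ell(X)\le \rk K_0(X)$, with equality if some collection is full.
Such collections are a main reason for studying immaculate line bundles,
whose distribution in the Picard group is described in \cite{ABKW,BorisovDuncan}.

\smallskip
King's conjecture \cite{King} predicted a full collection of line bundles that is
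also \emph{strong}, meaning that it has no higher $\operatorname{Ext}$ groups in
either direction. Hille and Perling disproved this for surfaces \cite{HP1}, and
Micha{\l}ek gave further counterexamples \cite{Michalek}.
Once the word ``strong'' is dropped, however, every toric surface has a full
collection of line bundles \cite{HP2}. Moreover, every smooth projective toric variety
has a full exceptional collection of objects of the derived category \cite{Kawamata}.
In the other direction, Efimov \cite{Efimov} found toric Fano varieties of Picard
rank three for which $\ell(X)/\rk K_0(X)$ is less than any given number
greater than $3/4$. His explicit examples with no full collection of line bundles
have dimension in the hundreds. To our knowledge, it has remained open whether
such examples exist in low dimension, and whether the ratio is
bounded away from zero in each dimension.

\smallskip
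The following statement settles both questions.

\begin{theorem}\label{thm:ratio}
For every $d\ge 3$ and every $\varepsilon>0$, there is a smooth projective toric
variety $X$ of dimension $d$ with
\[
\ell(X)<\varepsilon \rk K_0(X).
\]
In particular, there are smooth projective toric threefolds with no full
exceptional collection of line bundles.
\end{theorem}

For threefolds we obtain much more, namely the exact exponent that governs
$\ell(X)$ in the worst case. Throughout the paper we put
\[
\kappa:=\log_3 2=0.6309\ldots
\]

\begin{theorem}\label{thm:main}
\leavevmode
\begin{enumerate}
\item There is a constant $C>0$ such that every smooth proper toric threefold $X$
satisfies $\ell(X)\ge C\,(\rk K_0(X))^{\kappa}$.
\item For every $\gamma>\kappa$, there are smooth projective toric threefolds $X$
with $\rk K_0(X)$ arbitrarily large and $\ell(X)\le(\rk K_0(X))^{\gamma}$.
\end{enumerate}
\end{theorem}

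\begin{remark}
Theorem~\ref{thm:ratio} follows by applying Theorem~\ref{thm:main}(b) with
$\gamma<1$ and passing to $X\times\mathbb{P}^{d-3}$. This multiplies the rank of $K_0$ by
$d-2$. Given an exceptional collection on the product, sort its members by their
degree on $\mathbb{P}^{d-3}$ modulo $d-2$. No line bundle on $\mathbb{P}^{d-3}$ of
degree divisible by $d-2$ is immaculate, so by the K\"unneth formula each class gives an
exceptional collection on $X$. Hence $\ell(X\times\mathbb{P}^{d-3})\le(d-2)\ell(X)$.
\end{remark}

The number $\kappa$ comes from graph theory. Moon and Moser \cite{MoonMoser} found
triangulations of the sphere with $n$ vertices in which every path has length
$O(n^\kappa)$, and Chen and Yu \cite{ChenYu} proved that this is extremal.
Part (a) follows quickly from the latter result, because a cycle in the graph of the
fan yields an exceptional collection. The work is in part (b). We first realize
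a version of the Moon--Moser construction inside a large lattice triangle. We then
complete the cone over this triangle to a projective fan in such a way that any
exceptional collection is essentially controlled by a small number of paths.

\section{Sign Patterns}
\label{sec:signs}

From now on $X$ is a smooth proper toric threefold, with fan $\Sigma$ in
$\mathbb{R}^3$. We regard $\Sigma$ also as a triangulation of the $2$-sphere, whose
\emph{vertices} are the primitive generators $r\in\mathbb{Z}^3$ of the rays.
A set $I$ of vertices is \emph{connected} if the induced subcomplex $\Sigma|_I$ is
nonempty and connected. Paths and cycles do not repeat vertices.
The rank of $K_0(X)$ is the number of maximal cones, which is $2n-4$ if there are
$n$ vertices.

\smallskip
Let $D_r$ be the invariant divisor of the vertex $r$. An integer-valued function $u$ on
the vertices defines a line bundle $\mathcal{O}(u):=\mathcal{O}(\sum u(r)D_r)$.
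For $m\in\mathbb{Z}^3$ put
\[
u_m(r):=u(r)+\langle m,r\rangle .
\]
The functions $u_m$ are exactly those that define the same line bundle as $u$.
We say that $r$ is \emph{negative at $m$} if $u_m(r)<0$, and \emph{nonnegative at $m$}
otherwise. If $I_m$ is the set of vertices that are negative at $m$, then
\begin{equation}\label{eq:coh}
H^i(X,\mathcal{O}(u))\cong\bigoplus_{m\in\mathbb{Z}^3}\widetilde{H}^{i-1}(\Sigma|_{I_m},k);
\end{equation}
see \cite[Theorem 9.1.3]{CLS} or \cite[Proposition 4.1]{BorisovHua}.
By Alexander duality, $\Sigma|_I$ has no reduced cohomology exactly when both $I$ and its
complement are connected. This gives the criterion that we will use throughout.

\begin{proposition}\label{prop:connected}
The line bundle $\mathcal{O}(u)$ is immaculate if and only if, at every
$m\in\mathbb{Z}^3$, the set of negative vertices and the set of nonnegative vertices
are both connected.
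\end{proposition}

In particular, if $\mathcal{O}(u)$ is immaculate, then so is its Serre dual
$\mathcal{O}(-1-u)$.

\smallskip
On a toric surface, the partial sums of the cycle of invariant curves form an
exceptional collection \cite{HP2}. Here is the analog for threefolds.

\begin{proposition}\label{prop:cycle}
If the graph of $\Sigma$ has a cycle of length $s$, then $\ell(X)\ge s$.
\end{proposition}

\begin{proof}
For a set $I$ of vertices put $D_I=\sum_{r\in I}D_r$. This divisor has simple normal
crossings, so there is an exact sequence
\[
0\to\mathcal{O}(-D_I)\to\mathcal{O}_X\to\bigoplus_{r\in I}\mathcal{O}_{D_r}
\to\bigoplus_{\{r,r'\}\subseteq I}\mathcal{O}_{D_r\cap D_{r'}}\to\cdots .
\]
Each nonempty intersection is a proper toric variety, so its structure sheaf has only
$H^0=k$. It follows that
$H^i(X,\mathcal{O}(-D_I))\cong\widetilde{H}^{i-1}(\Sigma|_I,k)$
(compare \cite[Section 5]{ABKW}). Thus $\mathcal{O}(-D_I)$ is immaculate whenever $I$ and
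its complement are connected.

Let $r_1,\ldots,r_s$ be the cycle. Since the graph is connected, we can partition its
vertices into connected sets $B_1,\ldots,B_s$ with $r_i\in B_i$. Any union of
cyclically consecutive sets $B_i$ is connected. For $1\le i<j\le s$, both
$B_{i+1}\cup\cdots\cup B_j$ and its complement are such unions. Therefore the line bundles
$\mathcal{O}(D_{B_1}+\cdots+D_{B_j})$, for $1\le j\le s$, form an exceptional collection.
\end{proof}

To bound $\ell(X)$ from above, we may discard a small closed subset of $X$.

\begin{lemma}\label{lem:K}
Let $U\subseteq X$ be an invariant open subset whose complement consists of $N'$
orbits. If the members of an exceptional collection $\mathcal{L}_1,\ldots,\mathcal{L}_s$
restrict to at most $N$ isomorphism classes on $U$, then $s\le N+N'$.
\end{lemma}

\begin{proof}
The classes $[\mathcal{L}_j]\in K_0(X)$ are linearly independent, because their matrix of
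Euler pairings is unitriangular. Their span has an image of rank at most $N$ in $K_0(U)$.
The Grothendieck group of a torus is $\mathbb{Z}$. Applying the localization sequence to
one orbit at a time, we see that the kernel of $K_0(X)\to K_0(U)$ is generated by $N'$
elements.
\end{proof}

\section{Lattice Triangulations with Short Paths}
\label{sec:triangulations}

Let $T$ be a triangle with vertices in $\mathbb{Z}^2$, and let $A(T)$ be twice its area.
For a nonzero linear function $m$, let $W_m(T)$ be the length of the interval $m(T)$.
The \emph{lattice width} $W(T)$ is the minimum of $W_m(T)$ over all nonzero integral $m$.
A lattice segment is \emph{primitive} if its only lattice points are its ends.
The goal of this section is the following result.

\begin{proposition}\label{prop:triangulation}
For every $\gamma>\kappa$ there is a constant $C$ with the following property.
Let $\tau$ be a lattice triangle with primitive sides and $W(\tau)^2\ge A(\tau)/4$.
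Then $\tau$ has a unimodular triangulation, obtained by a sequence of star subdivisions,
in which every path of interior vertices has fewer than $CA(\tau)^\gamma$ vertices.
\end{proposition}

Following Moon and Moser \cite{MoonMoser}, we repeatedly cut each triangle into three at
an interior point. A path can enter at most two of the three pieces, so we would like
all three to have the same area. The difficulty is that some pieces then become too thin
for the process to continue. We will therefore balance a quantity that
penalizes thinness, in the spirit of the height functions of \cite{EskinMargulis}.

\smallskip
We need three elementary facts. For primitive $m$ we have $A(T)=W_m(T)L_m(T)$, where
$L_m(T)$ is the lattice length of the longest chord of $T$ parallel to $\ker m$.
Consequently
\begin{equation}\label{eq:width}
\frac{W_m(T')}{W_m(T)}\ge\frac{A(T')}{A(T)}
\qquad\text{and}\qquad
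W_m(T)\,W_{m'}(T)\ge A(T)
\end{equation}
for every triangle $T'\subseteq T$ and all linearly independent integral $m,m'$.
Also, the real $m$ with $W_m(T)<W(T)$ fill a centrally symmetric hexagon of area
$3W(T)^2/A(T)$. Minkowski's theorem gives
\begin{equation}\label{eq:minkowski}
W(T)^2\le\tfrac43A(T).
\end{equation}

\begin{lemma}\label{lem:visible}
For every $\eta>0$ there is a constant $C$ with the following property. Let $T$ be a
lattice triangle with $W(T)\ge C\log(2A(T))$, and let $y\in T$. Then there is a lattice
point $y'$ that is joined to the three vertices of $T$ by primitive segments, and whose
barycentric coordinates differ from those of $y$ by at most $\eta$.
\end{lemma}

\begin{proof}
Write $A=A(T)$ and $W=W(T)=W_m(T)$. Let $e_1$ be a primitive vector in $\ker m$. By
\eqref{eq:minkowski} we have $L_m(T)\ge\frac34W$, so $e_1\in\frac{4}{3W}(T-T)$.
The set $\frac1W(T-T)$ contains a vector on which $m$ equals $1$. Changing it by at most
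$\frac12e_1$ gives a lattice vector $e_2$. Thus $e_1,e_2$ is a lattice basis contained in
$\frac2W(T-T)$. Translation by either vector changes barycentric coordinates by at most
$2/W$. Since determinants of vectors in $T-T$ are at most $A$ in absolute value, the
coordinates of any vector of $T-T$ in this basis are at most $2A$ in absolute value.

Choose a lattice point $y_0$, with both coordinates within $1$ of those of $y$, that is
not congruent modulo $2$ to any vertex of $T$. Consider the $H^2$ points
\[
y'=y_0+2ie_1+2je_2,\qquad 0\le i,j<H .
\]
Their barycentric coordinates are within $8H/W$ of those of $y$.

Fix a vertex $x$ of $T$. If the segment from $x$ to $y'$ is not primitive, then some odd
prime $p$ divides $y'-x$. A given prime $p\le H$ excludes at most $(H/p+1)^2$ points.
At most one value of $i$ makes the first coordinate of $y'-x$ zero, and we exclude those
$H$ points. For every other $i$, this coordinate has at most $\log_2(2A+2H)$ prime
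factors, and each factor $p>H$ excludes at most one $j$. The sum of $p^{-2}$ over odd
primes is less than $1/4$. So the three vertices together exclude at most
\[
\tfrac34H^2+O\bigl(H\log(2AH)\bigr)
\]
points. This is less than $H^2$ when $H=\lceil C'\log(2A)\rceil$ for a large absolute
constant $C'$. It remains to choose $C$ so that $8H/W\le\eta$.
\end{proof}

An interior point cuts $T$ into three triangles $T_0,T_1,T_2$. Given $m$, we put
\[
\lambda_i=A(T_i)/A(T)\qquad\text{and}\qquad\phi_i=W_m(T_i)/W_m(T).
\]
The $\lambda_i$ are the barycentric coordinates of the point. The next lemma does not
involve the lattice.

\begin{lemma}\label{lem:balance}
Suppose that $\sigma\ge0$ and $1/(1+\sigma)>\kappa$, so that $\nu:=3^{-1/(1+\sigma)}$
lies in $[\frac13,\frac12)$. For every triangle $T$ and every nonzero $m$, there is an
interior point of $T$ such that
\[
\lambda_i\ge1-2\nu\qquad\text{and}\qquad\lambda_i^{1+\sigma}\phi_i^{-2\sigma}\le\tfrac13
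\qquad\text{for }i=0,1,2 .
\]
\end{lemma}

\begin{proof}
Put $\beta=2\sigma/(1+\sigma)$. Then $0\le\beta<3/4$ and $\nu=3^{\beta/2-1}$, and the
second inequality reads $\lambda_i\le\nu\phi_i^\beta$. After an affine change of $m$, its
values at the vertices opposite to $T_0,T_1,T_2$ are $0,\mu,1$ with
$0\le\mu\le\frac12$. We take $\lambda_1=\nu$. Then $\phi_1=1$, $\phi_0\ge1-\mu$ and
$\phi_2\ge\nu\mu+\lambda_2$. So it is enough to find $\lambda_0,\lambda_2\ge1-2\nu$ with
\[
\lambda_0+\lambda_2=1-\nu,\qquad\lambda_0\le\nu(1-\mu)^\beta,\qquad
\lambda_2\le\nu(\nu\mu+\lambda_2)^\beta .
\]
These conditions define a convex set of triples $(\mu,\lambda_0,\lambda_2)$. Hence we
only need to treat $\mu=\frac12$ and $\mu=0$.

For $\mu=\frac12$ take $\lambda_0=\lambda_2=(1-\nu)/2$. The conditions become
$\nu(1+2^{1-\beta})\ge1$. By the inequality of arithmetic and geometric means,
\[
\nu(1+2^{-\beta}+2^{-\beta})\ge3\nu\,2^{-2\beta/3}=(27/16)^{\beta/6}\ge1 .
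\]

For $\mu=0$ take $\lambda_0=\nu$ and $\lambda_2=1-2\nu$. We must check that
$(1-2\nu)^{1-\beta}\le\nu$. The same inequality of means gives $\nu^2(1-2\nu)\le1/27$,
that is, $1-2\nu\le3^{-1-\beta}$. Thus $(1-2\nu)^{1-\beta}\le3^{\beta^2-1}\le\nu$ if
$\beta\le\frac12$. Since $\nu$ increases with $\beta$, the remaining range is covered by
three estimates:
\[
\begin{array}{lll}
0.5\le\beta\le0.6: & \nu\ge0.4386, & (1-2\nu)^{1-\beta}\le0.1228^{0.4}<0.433,\\
0.6\le\beta\le0.7: & \nu\ge0.4634, & (1-2\nu)^{1-\beta}\le0.0732^{0.3}<0.457,\\
0.7\le\beta<0.75: & \nu\ge0.4896, & (1-2\nu)^{1-\beta}\le0.0208^{0.25}<0.380.
\end{array}
\]
This completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:triangulation}]
Choose $\gamma'$ with $\kappa<\gamma'<\min(\gamma,1)$, and put
\[
\sigma_0=1/\gamma'-1,\qquad\lambda=\tfrac12\bigl(1-2\cdot3^{-\gamma'}\bigr)>0,
\qquad B=\log(1/\lambda).
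\]
Since $3^{\gamma'}>2$, we can choose $\varepsilon>0$ such that
$\theta:=\frac13\exp(\varepsilon+\varepsilon B^2/2)$ satisfies $2\theta^{\gamma'}\le1$.
Below, $C$ denotes various constants that depend only on these choices.

Let $f$ be the continuously differentiable function with $f(x)=0$ for $x\le B$ and
$f'(x)=\min(\sigma_0,\varepsilon(x-B))$ for $x\ge B$. For a lattice triangle $T$ define
\[
x(T)=\log\frac{A(T)}{W(T)^2},\qquad\Phi(T)=A(T)\,e^{f(x(T))}.
\]
By hypothesis $\Phi(\tau)\le CA(\tau)$. Since $f(x)\ge\sigma_0x-C$ for all $x$, we also
have
\begin{equation}\label{eq:Phi}
A(T)^{1+\sigma_0}\le C\,W(T)^{2\sigma_0}\,\Phi(T).
\end{equation}

We claim that there is a number $W_0=C\log(2A(\tau))$ with the following property.
If $T\subseteq\tau$ has primitive sides and $W(T)\ge W_0$, then $T$ can be cut at a
lattice point into triangles $T_0,T_1,T_2$ with primitive sides and
$\Phi(T_i)\le\theta\,\Phi(T)$.

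To prove the claim, choose $m$ with $W_m(T)=W(T)$, and put $\sigma=f'(x(T))$. The point
given by Lemma~\ref{lem:balance} has $\phi_i\ge\lambda_i\ge2\lambda$. Moving its
barycentric coordinates by at most $\eta$ changes each $\phi_i$ by at most $3\eta$.
So Lemma~\ref{lem:visible}, with $\eta$ small in terms of $\lambda$ and $\varepsilon$,
provides a lattice point for which the new sides are primitive and
\[
\lambda_i\ge\lambda,\qquad\lambda_i^{1+\sigma}\phi_i^{-2\sigma}\le e^{\varepsilon}/3 .
\]
By \eqref{eq:width} we have $\lambda_i\le W(T_i)/W(T)\le1$, and so
$|x(T_i)-x(T)|\le B$. As $f'$ has Lipschitz constant $\varepsilon$, it follows that
\[
\frac{\Phi(T_i)}{\Phi(T)}\le\lambda_i\,e^{\sigma(x(T_i)-x(T))}\,e^{\varepsilon B^2/2}.
\]
If $\sigma=0$, the right side is at most $\theta$. If $\sigma>0$, then $x(T)>B$, and for
every integral $m'$ independent of $m$ the inequalities \eqref{eq:width} give
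\[
W_{m'}(T_i)\ge\lambda W_{m'}(T)\ge\lambda A(T)/W(T)>W(T)\ge W_m(T_i).
\]
Hence $W(T_i)=\phi_iW(T)$ and $e^{x(T_i)-x(T)}=\lambda_i\phi_i^{-2}$. Again the right side
is at most $\theta$, and the claim is proved.

\smallskip
Starting from $\tau$, apply the claim until every triangle has lattice width less than
$W_0$. This process ends because the areas decrease. If a final triangle $T$ is
reached after $j$ cuts, then $\Phi(T)\le C\theta^jA(\tau)$. Raising \eqref{eq:Phi} to the
power $\gamma'$, we obtain
\begin{equation}\label{eq:leaf}
2^jA(T)\le C\,W_0^{2}\,(2\theta^{\gamma'})^j\,A(\tau)^{\gamma'}\le CA(\tau)^\gamma .
\end{equation}
All remaining lattice points are interior to final triangles. Star subdivisions at these
points, in any order, complete the unimodular triangulation.

For a triangle $T$ that occurs in the process, let $F(T)-1$ be the largest number of
vertices of a path among the interior lattice points of $T$. If $T$ is final, then
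$F(T)\le A(T)$ by Pick's formula. Otherwise, deleting the cutting point from such a path
leaves at most two paths, each interior to a single $T_i$. Thus
$F(T)\le2\max_iF(T_i)$, and \eqref{eq:leaf} gives $F(\tau)\le CA(\tau)^\gamma$.
\end{proof}

\section{The Threefolds}
\label{sec:fan}

In this section we place a triangle $\tau$ at height one in a projective fan, where the
\emph{height} of a vector is its last coordinate. Two sides of $\tau$ will be attached to
short chains of very negative curves.

\smallskip
Consider the vectors
\[
a=(0,0,1),\qquad\bar a=(-1,0,-1),\qquad o=(1,-1,0),
\]
\[
v=(1,0,0),\qquad v'=(0,1,0).
\]
The vectors $a,\bar a,o,v'$ define the fan of $\mathbb{P}^3$. Its star subdivision at
$v=o+v'$ is the fan $\Sigma_0$ of the blow-up of a line. We will only subdivide the two
cones $\langle a,v,v'\rangle$ and $\langle\bar a,v,v'\rangle$ of $\Sigma_0$, and the
cycle $a,v,\bar a,v'$ that bounds their union will stay intact. The new vertices are
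called \emph{inner}.

\smallskip
Fix integers $g\ge1$ and $R\ge11$. Define $P_{-1}=-1$, $P_0=0$ and
$P_{i+1}=RP_i-P_{i-1}$, so that $P_{i+1}\ge(R-1)P_i$ for $i\ge0$. Put
\[
w_i=(P_i-P_{i-1},\,P_i,\,0),\qquad w'_i=(P_i,\,2P_i-P_{i-1},\,0).
\]
Both sequences satisfy the same recurrence as the $P_i$, and they start at $w_0=v$ and
$w'_0=v'$. In the plane of height zero we have
$\det(w_i,w_{i+1})=\det(w'_{i+1},w'_i)=1$. For $i\ge1$, the slopes of the $w_i$ increase
from $1$ and are at most $10/9$, while those of the $w'_i$ decrease from $2$ and are at
least $19/10$.

\smallskip
Let $p=P_{g+1}$ and $q=P_g$. These are coprime, with $p\ge10q$ and $p\ge(R-1)^g$. Put
\[
b=a+w_{g+1},\qquad c=a+w'_{g+1},
\]
and let $\tau$ be the triangle with vertices $a,b,c$. Since $c-b=(q,p-q,0)$, all sides of
$\tau$ are primitive. In the lattice basis $w_1,w'_1$ of the plane,
\[
b-a=(p-2q)w_1+qw'_1,\qquad c-a=qw_1+(p-q)w'_1 .
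\]
It follows that $W(\tau)\ge p-3q\ge0.7p$, and that
\begin{equation}\label{eq:V}
V:=A(\tau)=p^2-3pq+q^2\in[0.7p^2,\,p^2].
\end{equation}
So Proposition~\ref{prop:triangulation} applies to $\tau$.

\begin{proposition}\label{prop:fan}
Every unimodular triangulation of $\tau$ that is obtained by star subdivisions extends to
a smooth projective fan $\Sigma$ that refines $\Sigma_0$ and has the following properties.
\begin{enumerate}
\item Every inner vertex $(x,y,h)$ satisfies $1\le x\le y$ and $h\in\{0,1\}$.
\item The cycle $a,v,\bar a,v'$ separates the inner vertices from $o$, and the neighbors
of $o$ are $a,v,\bar a$.
\item In cyclic order, the neighbors of $a$ are
\[
\bar a,\ o,\ v,\ w_1,\ldots,w_g,\ b,\ldots,c,\ w'_g,\ldots,w'_1,\ v',
\]
where those between $b$ and $c$ are interior to $\tau$.
\item Only $O(p)$ cones of $\Sigma$ are not contained in the cone over $\tau$.
\end{enumerate}
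\end{proposition}

\begin{proof}
First make star subdivisions of $\Sigma_0$ at $w_1,\ldots,w_g$ and $w'_1,\ldots,w'_g$.
Write $w=w_g$ and $w'=w'_g$. All maximal cones are now smooth, except possibly
$\langle a,w,w'\rangle$ and $\langle\bar a,w,w'\rangle$.

The vectors $b,c$ are interior to $\langle a,w,w'\rangle$. We divide this cone into
\[
\langle a,w,b\rangle,\qquad\langle a,c,w'\rangle,\qquad\langle a,b,c\rangle,\qquad
\langle w,b,c,w'\rangle .
\]
To see that this is a projective subdivision, assign the value $0$ to $a,w,w'$ and the
value $1$ to $b,c$. On the four cones, these values are interpolated by the linear functions
\[
\det(w,\,\cdot\,),\qquad\det(\,\cdot\,,w'),\qquad\det(\,\cdot\,,c-b)/V,\qquad
\text{height},
\]
where the determinants use the first two coordinates. The vector $c-b$ has slope at least
$9$, so $\det(w,c-b)$ and $\det(w',c-b)$ are positive. Hence each function is strictly
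greater than the assigned value at those of the five vectors that are not in its cone.
We obtain a strictly concave piecewise linear function that vanishes on the boundary of
$\langle a,w,w'\rangle$. Extending it by zero and adding a small multiple to a strictly
concave support function shows that the new fan is projective. The first two of the
four cones are smooth.

All further steps are star subdivisions, which preserve projectivity. Subdivide at
$z=(2,3,0)$. This replaces $\langle w,b,c,w'\rangle$ by $\langle w,b,z\rangle$,
$\langle b,c,z\rangle$ and $\langle c,w',z\rangle$. The plane cones $\langle w,z\rangle$
and $\langle z,w'\rangle$ have index at most $q$, so we can resolve them by adding at
most $2q$ vertices of height zero. Since $b,c,\bar a$ have height $\pm1$, the only
maximal cones that may still be singular are $\langle a,b,c\rangle$ and
$\langle b,c,z\rangle$.

The cone $\langle b,c,z\rangle$ has index $2p-5q$, and we give it the economic resolution
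of \cite{Danilov}. Explicitly, suppose that $\langle r,r',z\rangle$ has index $j>1$,
where $[r,r']$ is a primitive segment at height one. The segment $[r,r']+z/j$ lies on an
adjacent lattice line, and it contains a lattice point $r''$ in its interior. The cone
$\langle r,r',r''\rangle$ is smooth, while $\langle r,r'',z\rangle$ and
$\langle r'',r',z\rangle$ are cones of the same kind whose indices add up to $j$. By
induction, fewer than $2p$ new vertices suffice, all of height one.

Finally, subdivide $\langle a,b,c\rangle$ according to the given triangulation of $\tau$.
Every new vertex projects to a nonzero vector in the plane cone spanned by $(1,1)$ and
$(1,2)$, which proves (a). Properties (b) and (c) can be read off from the construction.
The complement of the interior of $\tau$ is a triangulated disc with $O(p)$ vertices,
which proves (d).
\end{proof}

\section{Proof of the Main Theorem}

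Let $X$ be the toric threefold of a fan from Proposition~\ref{prop:fan}. Every line bundle
on $X$ is $\mathcal{O}(u)$ for a unique function $u$ with $u(a)=u(v)=u(v')=0$, and we call
such a function \emph{normalized}. Put $e=u(\bar a)$. At $m=(\alpha,\beta,t)$ we have
\[
u_m(a)=t,\qquad u_m(v)=\alpha,\qquad u_m(v')=\beta,
\]
\[
u_m(\bar a)=e-\alpha-t,\qquad u_m(o)=u(o)+\alpha-\beta .
\]
The normalized function of the Serre dual is
\[
u^*(r)=-1-u(r)+\langle(1,1,1),r\rangle .
\]

We will use Proposition~\ref{prop:connected} without further mention, along with the
following case of the Jordan curve theorem. A cycle through $a$ enters and leaves by two
neighbors of $a$, which divide the other neighbors into two arcs. Any path from one arc to
the other must meet the cycle.

\begin{lemma}\label{lem:inner}
If $u$ is normalized and $\mathcal{O}(u)$ is immaculate, then $e\le3$, and
$-6y\le u(r)\le8y$ for every inner vertex $r=(x,y,h)$.
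\end{lemma}

\begin{proof}
Put $\alpha=\max(0,e+2)$. We first show that every inner vertex satisfies
\begin{equation}\label{eq:inner}
u(r)\ge-\alpha x-y .
\end{equation}
Suppose that this fails for $r$, and consider
\[
m_1=(\alpha,0,0),\qquad m_2=(\alpha,1,e-\alpha),\qquad m_3=(\alpha,0,e-\alpha+1).
\]
Then $r$ is negative at $m_1$ and at $m_2$. Among $a,v,\bar a,v'$, the only negative
vertex at $m_1$ is $\bar a$, and the only one at $m_2$ is $a$. So there is a path from $r$
to $\bar a$ that is negative at $m_1$, and a path from $r$ to $a$ that is negative at
$m_2$, both running through inner vertices.

On inner vertices $u_{m_3}\le\min(u_{m_1},u_{m_2})$, because $e-\alpha+1<0$ and
$0\le h\le y$. Both $a$ and $\bar a$ are negative at $m_3$. Hence, at $m_3$, there is a
negative path from $a$ to $\bar a$ through inner vertices. With the edge $a\bar a$, it
forms a negative cycle that separates the nonnegative vertices $v$ and $v'$. This
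contradiction proves \eqref{eq:inner}.

Now assume that $e\ge1$. At $(0,-1,0)$, the three neighbors of $o$ are nonnegative and
$v'$ is negative. So $o$ is nonnegative, which means that $u(o)\ge-1$. It follows that all
five vertices of $\Sigma_0$ are nonnegative at $(e,e-1,0)$. Some inner vertex $r$ must then
be negative, and \eqref{eq:inner} gives
\[
0>u(r)+ex+(e-1)y\ge(e-2)y-2x\ge(e-4)y .
\]
Thus $e\le3$ in all cases. So $\alpha\le5$, and \eqref{eq:inner} yields $u(r)\ge-6y$. The
same bound for $u^*$ yields $u(r)\le6y-1+x+y+h\le8y$.
\end{proof}

Let $(r_0,\ldots,r_{g+1})$ be either of the two sequences
\[
(w_0,\ldots,w_g,b),\qquad(w'_0,\ldots,w'_g,c).
\]
For $1\le i\le g$ and normalized $u$, put
\[
\delta_i(u)=u(r_{i-1})-R\,u(r_i)+u(r_{i+1}).
\]
This is the degree of $\mathcal{O}(u)$ on the curve $D_a\cap D_{r_i}$. The important point
in the next lemma is that the lower bound does not depend on $R$.

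\begin{lemma}\label{lem:degrees}
If $u$ is normalized and $\mathcal{O}(u)$ is immaculate, then
$-7\le\delta_i(u)\le R+5$.
\end{lemma}

\begin{proof}
For each integer $j$ with $0\le j<\delta_i(u)-R$, there is a unique $m=(\alpha,\beta,0)$
with $u_m(r_{i-1})=j$ and $u_m(r_i)=-1$. It satisfies
$u_m(r_{i+1})=\delta_i(u)-R-j\ge1$. Different values of $j$ give different values of
$\alpha$, because the second coordinate of $r_i$ is not zero.

Suppose that $\alpha\ne e+1$, and put $m'=(\alpha,\beta,-1)$. At $m'$, the vertex $a$ is
negative while $r_{i-1}$ and $r_{i+1}$ are nonnegative. Join these two by a path that is
nonnegative at $m'$. This path stays nonnegative at $m$. Indeed, $\bar a$ is the only vertex
whose value drops, and it does not change sign since $\alpha\ne e+1$. Adding $a$ to the path
produces a cycle that is nonnegative at $m$.

The vertex $r_i$ is negative at $m$, and the cycle separates it from all other neighbors of
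$a$ that are not on the cycle. So every neighbor of $a$ except $r_i$ is nonnegative at $m$.
Applying this to $v$ and $\bar a$, we find $0\le\alpha\le e\le3$.

We conclude that $\alpha\in\{0,1,2,3,e+1\}$, and therefore $\delta_i(u)-R\le5$. The lower
bound follows by applying this to $u^*$, since $\delta_i(u)+\delta_i(u^*)$ equals $R-2$
for $i<g$ and $R-1$ for $i=g$.
\end{proof}

\begin{lemma}\label{lem:classes}
Let $\mathcal{O}(u^1),\ldots,\mathcal{O}(u^s)$ be an exceptional collection, with each
$u^j$ normalized. Then the pair $(u^j(b),u^j(c))$ takes at most $C_gR$ values, where $C_g$
depends only on $g$.
\end{lemma}

\begin{proof}
Let $\Delta^j\in\mathbb{Z}^{2g+2}$ consist of $u^j(w_1)$, $u^j(w'_1)$ and the numbers
$\delta_i(u^j)$ for both sequences. Since $u^j(w_0)=u^j(w'_0)=0$, the vector $\Delta^j$
determines $u^j(b)$ and $u^j(c)$. By Lemmas~\ref{lem:inner} and~\ref{lem:degrees}, all
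coordinates of $\Delta^i-\Delta^j$ lie in $[-12,R+5]$ when $i<j$.

Let $\mu^j$ be the coordinatewise minimum of $\Delta^1,\ldots,\Delta^j$. Each coordinate of
$\mu^j$ is nonincreasing in $j$, and it drops by at most $R+5$ in total. So $\mu^j$ takes at
most $(2g+2)(R+5)+1$ values. Finally, all coordinates of $\Delta^j-\mu^j$ lie in $[0,12]$,
which leaves at most $13^{2g+2}$ possibilities for this difference.
\end{proof}

\begin{lemma}\label{lem:blob}
Suppose that $u$ is normalized, $\mathcal{O}(u)$ is immaculate and $u(b)=u(c)=0$. Then $u$
takes only the values $0$ and $-1$ on $\tau$, and the set of vertices of $\tau$ where
$u=-1$ is empty or connected.
\end{lemma}

\begin{proof}
The cycle $a,b,c$ separates the interior vertices of $\tau$ from those outside $\tau$. At
$(0,0,-1)$ this cycle is negative and $v$ is nonnegative. So all interior vertices are
negative, which means that $u\le0$ on $\tau$.

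Suppose that the minimum of $u$ on $\tau$ is $-j<0$. At $(0,0,t)$ with $0\le t\le j-1$, the
cycle is nonnegative and some interior vertex is negative. Hence all vertices outside
$\tau$ are nonnegative. For $t=0$, this shows that $u\ge0$ outside $\tau$ and that the set
where $u<0$ is a connected subset of $\tau$. For $t=j-1$, it shows that $e\ge j-1$.

If $j\ge2$, put $m=(1,1,j-2)$. Then $u_m(\bar a)=e-j+1\ge0$, and $\langle m,r\rangle\ge0$
for every other vertex $r$. For the interior vertices of $\tau$ we even have
$\langle m,r\rangle\ge j$, by Proposition~\ref{prop:fan}(a). So no vertex is negative at
$m$, which is impossible. Therefore $j=1$.
\end{proof}

We can now assemble the pieces.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The theorem of Chen and Yu \cite{ChenYu} states that there is a constant $C>0$ such that
every $3$-connected planar graph with $n$ vertices has a cycle of length at least
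$Cn^\kappa$. The graph of a triangulated $2$-sphere is planar and $3$-connected. Since
$\rk K_0(X)=2n-4$, part (a) follows from Proposition~\ref{prop:cycle}.

\smallskip
For part (b), choose $\gamma_0>\kappa$ and $g\ge1$ with $\gamma_0+\frac1{2g}<\gamma$.
Given $R$, triangulate $\tau$ by Proposition~\ref{prop:triangulation} with exponent
$\gamma_0$, and let $X$ be the threefold provided by Proposition~\ref{prop:fan}. Below,
$C$ denotes various constants that do not depend on $R$.

Take an exceptional collection $\mathcal{O}(u^1),\ldots,\mathcal{O}(u^s)$ with normalized
$u^j$, and consider the members with one fixed value of $(u^j(b),u^j(c))$.
Lemma~\ref{lem:blob} applies to $u^i-u^j$ for any two of them with $i<j$. So the distinct
restrictions of these functions to $\tau$ form a chain $f_0\le f_1\le\cdots\le f_n$, in
which $f_j-f_i$ is the indicator function of a connected set of interior vertices for all
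$i<j$.

Let $B_j$ be the support of $f_j-f_{j-1}$. The sets $B_1,\ldots,B_n$ are disjoint and
connected, and each union $B_j\cup B_{j+1}$ is connected. Hence there is a path that passes
through $B_1,\ldots,B_n$ in turn. It consists of at least $n$ interior vertices of $\tau$,
so $n+1\le CV^{\gamma_0}$.

Combining this with Lemma~\ref{lem:classes}, we see that the functions $u^j$ have at most
$CRV^{\gamma_0}$ different restrictions to $\tau$. Let $U\subset X$ be the open toric
subvariety given by the cones of $\Sigma$ that lie in the cone over $\tau$. The restriction
of $\mathcal{O}(u)$ to $U$ depends only on the restriction of $u$ to $\tau$. By
Lemma~\ref{lem:K} and Proposition~\ref{prop:fan}(d),
\[
\ell(X)\le CRV^{\gamma_0}+Cp .
\]
From \eqref{eq:V} and $p\ge(R-1)^g$ we get $p\le CV^{1/2}$ and $R\le CV^{1/(2g)}$. As
$\gamma_0>\frac12$, it follows that $\ell(X)\le CV^{\gamma_0+1/(2g)}$. This is at most
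$V^\gamma$ when $R$ is large. Finally, the triangulation of $\tau$ has $V$ triangles, so
$\rk K_0(X)\ge V$, and $V$ tends to infinity with $R$.
\end{proof}

\begin{remark}
By Kawamata's theorem \cite{Kawamata}, our threefolds do have full exceptional collections.
Theorem~\ref{thm:main}(b) shows that the proportion of line bundles in any such collection
tends to zero. The same is true of the pairwise nonisomorphic indecomposable summands of a
tilting bundle, because the line bundles among them can be ordered into an exceptional
collection. We do not decide whether these threefolds have tilting bundles.
\end{remark}

\begin{remark}
The canonical class has degree at least $R-2$ on the curves $D_a\cap D_{r_i}$, so our
examples are far from Fano. The argument therefore says nothing about the
three-dimensional case of the conjecture of Borisov and Hua \cite{BorisovHua} on full
strong exceptional collections of line bundles on nef-Fano toric Deligne--Mumford stacks,
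which Efimov disproved in high dimension.
\end{remark}

\begin{remark}
Products with projective space carry the bound of Theorem~\ref{thm:main}(b) to every
dimension $d\ge3$, but we have proved that the exponent is optimal only for $d=3$. We have
also made no attempt to find the smallest Picard rank of a toric threefold with no full
exceptional collection of line bundles.
\end{remark}

\end{document}
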